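\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\newtheorem{ITheorem}{Theorem}
\newtheorem{ICorollary}[ITheorem]{Corollary}
\renewcommand{\theITheorem}{\Alph{ITheorem}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\End}{\operatorname{End}}
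\newcommand{\codim}{\operatorname{codim}}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\begin{document}

\title[A uniform relative Bogomolov theorem]{Heights for arbitrary polarizations\\ and a uniform relative Bogomolov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a generating subvariety of an abelian scheme over $\overline{\QQ}$.
We bound from below the essential minimum of the N\'eron--Tate height on the image of $X$ in a quotient, by a constant independent of the quotient.
The only condition is that the corank of the Betti map exceed an explicit integer $\delta$.
For products of elliptic curves, Hilbert--Blumenthal families and constant abelian varieties, $\delta=0$ and the condition is also necessary.
We deduce a Zilber--Pink--Bogomolov theorem in bounded height, and a Kronecker theorem for Moriwaki's heights which is uniform in the polarization.
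\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $A$ be an abelian variety over a finitely generated extension $K$ of $\QQ$.
Each polarization of $K$ defines a N\'eron--Tate height on $A(\overline{K})$.
For a big polarization, Moriwaki \cite{Mo} showed that this height vanishes only at torsion points, and he proved Bogomolov's conjecture for it.
Polarizations that are not big cannot be avoided, however.
One is used in his proof, and similar heights appear as limits when $K$ is specialized to number fields.
For them, non-torsion points of height zero exist.
In the language of specializations, the problem of controlling such points is the relative Bogomolov conjecture \cite{ZhICM,DGH}.
We study it for all quotients of $A$ and all polarizations at once.

Let $\cA\to S$ be an abelian scheme over a smooth variety over $k=\overline{\QQ}$, such that all endomorphisms of the geometric generic fiber are defined over $S$.
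Let $\hat h$ be the fiberwise N\'eron--Tate height of a symmetric, relatively ample line bundle.
Let $X\subseteq\cA$ be an irreducible subvariety which is \emph{generating}: it dominates $S$, and its generic point lies in no proper algebraic subgroup of the fiber.
For an abelian subscheme $\cB\subseteq\cA$ and $x\in\cA_s(k)$, we set
\[
\hat h_{\cB}(x)=\min_{y\in\cB_s(k)}\hat h(x-y).
\]
This is a N\'eron--Tate height on $\cA/\cB$.
If $2r$ is the generic rank of the Betti map of $X\to\cA/\cB$, we set
\[
e_X(\cB)=\codim\cB-r\ \geq\ \codim\cB-\dim X .
\]

We need one invariant of $\cA$.
The algebra $\End(\cA)\otimes\RR$ is a product of simple algebras $R_t$, and the local system $V=H_1(\cA_s,\RR)$ splits accordingly into pieces $V_t$.
Let $b_t$ be the least complex rank of a non-zero element of $R_t$ on the Lie algebra.
We call the \emph{type} $t$ \emph{constant} if it belongs to an isotrivial simple factor of $\cA$, \emph{moving} if the complex structure of $V_t$ is not locally constant, and \emph{unitary} otherwise.
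Put
\[
\delta=\sum_{t\ \mathrm{moving}}(b_t-1)+\sum_{t\ \mathrm{unitary}}\dim_{\CC}V_t .
\]
For instance, $\delta=0$ if each non-isotrivial simple factor is an elliptic curve, has real multiplication by a field of degree equal to its dimension, or is a surface with quaternionic multiplication.
For any power of a non-isotrivial family of dimension $b$ with endomorphism ring $\ZZ$, we have $\delta=b-1$.

\begin{ITheorem}[cf. Theorem~\ref{thm:points}]\label{thm:A}
There is an $\epsilon>0$, depending only on $X$ and $\hat h$, such that for every abelian subscheme $\cB$ with $e_X(\cB)>\delta$, the set
\[
\{x\in X(k)\mid \hat h_{\cB}(x)\leq\epsilon\}
\]
is not Zariski dense in $X$.
In particular, this holds whenever $\codim\cB>\dim X+\delta$.
\end{ITheorem}

In bounded height, all subgroups can be treated together.
Let $h$ be the Weil height of a projective embedding of $X$.

\begin{ITheorem}[cf. Theorem~\ref{thm:points}]\label{thm:B}
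With the same $\epsilon$, and for every real number $T$, the set
\[
\{x\in X(k)\mid h(x)\leq T,\ \ \hat h_{\cB}(x)\leq\epsilon\ \text{for some $\cB$ with $e_X(\cB)>\delta$}\}
\]
is not Zariski dense in $X$.
\end{ITheorem}

No non-degeneracy is assumed on $X$, and $\epsilon$ does not depend on $T$.
If $e_X(\cB)=0$, the Betti map is somewhere a submersion, so the points of $X$ that are torsion modulo $\cB$ are Zariski dense.
We therefore obtain a dichotomy.

\begin{ICorollary}
Assume $\delta=0$.
Then the essential minimum of $\hat h_{\cB}$ on $X$ is either $0$ or at least $\epsilon$, and it is $0$ exactly when $e_X(\cB)=0$.
\end{ICorollary}

The same proof applies to Moriwaki's heights.

\begin{ICorollary}[cf. Corollary~\ref{cor:Moriwaki}]\label{cor:D}
Let $d=\trdeg_{\QQ}K$, let $B$ be an abelian variety of dimension $b$ over $K$ with $\End(B_{\overline K})=\ZZ$, and let $P_1,\dots,P_r\in B(K)$ be independent.
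Fix a symmetric ample line bundle on $B$.
There is an $\epsilon>0$ such that, for every polarization $(\overline H_1,\dots,\overline H_d)$ of $K$ of geometric degree $D=\deg(H_1\cdots H_d)>0$, the N\'eron--Tate Gram matrix of $P_1,\dots,P_r$ has at most $\lceil d/b\rceil$ eigenvalues smaller than $\epsilon D$.
\end{ICorollary}

For $b=1$ this is optimal: for the polarization of the function field of $E^d$ built in \cite[Proposition~3.1.1]{Mo}, all $d$ projections have height zero.

Let us compare these results with earlier work.
For $\cB=0$ and fibered products of elliptic curves, the statement with $\codim\cB>\dim X$ is K\"uhne's theorem \cite{Ku}.
For curves in powers of an elliptic surface, DeMarco and Mavraki \cite{DM} treated all subgroups together, without a height bound.
Exact intersections are the subject of \cite{BC,GH}, and Ge \cite{Ge} proved a bounded height theorem for non-degenerate subvarieties.
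For a constant abelian variety, OpenAI \cite{OA1} has given a proof of the Zilber--Pink conjecture whose key theorem allows approximate relations and needs no height bound.
A preprint on the Zilber--Pink conjecture for mixed Shimura varieties \cite{OA2} has also been announced; we have not seen it.

The difficulty in Theorem~\ref{thm:A} is that the essential minimum is not known a priori to be lower semicontinuous in $\cB$.
As $\cB$ varies, the coordinates of the small points may have heights of very different sizes, and the abelian variety itself may move at each of these scales.
From \cite{OA1} we take the separation of scales, the passage to a rescaled limit of the subgroups, and the idea of comparing measures on the bounded factor only; none of its results is used.
The comparison of measures goes back to Ullmo \cite{Ul} and Zhang \cite{Zh}.
Letting monodromy act on the holomorphic variables alone is an idea found in \cite{ACZ,Ku}.
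The new ingredients are a version of Gao's rank formula \cite{GaBetti} for towers of fibrations (\S\ref{sec:rank}), the flatness of the limit measure (\S\ref{sec:equi}), and the deformation of that measure by monodromy (\S\ref{sec:null}).

We do not remove $\delta$, so the relative Bogomolov conjecture is not proved in general.
Nor do we remove the height bound in Theorem~\ref{thm:B}.
See Remark~\ref{rem:limits}.

\section{Adelic line bundles and height functionals}

We fix $k\subset\CC$ and an algebraically closed field $\KK$ of finite transcendence degree over $k$.
A \emph{model} of an algebraically closed subfield $F\subseteq\KK$ is a smooth quasi-projective $k$-variety whose function field is a subfield of $F$ with algebraic closure $F$.
We shrink models and pass to finite covers without comment.

We use the adelic line bundles of Yuan and Zhang \cite{YZ}, with absolute normalizations of heights and intersection numbers.
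A \emph{class} on a model $X$ of dimension $d$ is a real linear combination of nef adelic line bundles.
It is \emph{nef} if it is a limit of nef adelic $\QQ$-line bundles inside a finite-dimensional space of classes.
We write $M\leq L$ if $L-M$ is nef.
Let $\one$ be the nef class of height $1$ pulled back from $\operatorname{Spec}k$, so that $\deg(L_1\cdots L_d)=L_1\cdots L_d\cdot\one$ is the geometric degree.
We recall three facts from \cite[Chapters 4 and 5]{YZ}.
\begin{enumerate}
\item[(A1)] Intersection numbers of nef classes are non-negative.
A product containing more than $\dim Y+1$ classes pulled back from a variety $Y$ is zero.
\item[(A2)] (Yuan's inequality \cite{Yu}.) If $L,M$ are nef $\QQ$-line bundles and $L^{d+1}>(d+1)L^dM$, then a positive multiple of $L-M$ has a non-zero effective section.
\item[(A3)] If $L_1,\dots,L_d$ are nef with smooth metrics on $X(\CC)$, then $\deg(L_1\cdots L_d)=\int_{X(\CC)}c_1(L_1)\cdots c_1(L_d)$.
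\end{enumerate}
For a smooth real function $\phi$ on the complex points of a compactification of $X$, let $\OO(\phi)$ be the trivial bundle with its metric changed by $\phi$ at the place $k\subset\CC$ of a totally imaginary field of definition.
By (A3) no mass is lost at the boundary, so after a normalization
\[
L_1\cdots L_d\cdot\OO(\phi)=\int_{X(\CC)}\phi\,c_1(L_1)\cdots c_1(L_d).
\]

\begin{Definition}
A \emph{height functional} on $X$ is a linear form $\ell$ on classes of one of the following two kinds.
\begin{enumerate}
\item[(a)] $\ell(M)=\lim_{\cU}h_M(x)$, where $\cU$ is an ultrafilter on $X(k)$ containing all dense open sets and some set of bounded Weil height.
\item[(b)] $\ell(M)=H_1\cdots H_d\cdot M/\deg(H_1\cdots H_d)$, where the $H_i$ are nef and the denominator is positive.
\end{enumerate}
\end{Definition}

In both cases $\ell(\one)=1$, and $\ell\geq0$ on nef classes and on bundles with a non-zero effective section.
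Lifting $\cU$, or pulling back the $H_i$, along a tower of finite covers, we extend a height functional on a model of $\KK$ compatibly to all its models.
We then call it a height functional on $\KK$.
It is defined by pull-back on models of subfields.
Moreover, for each $m$ there is a height functional on $X^m$ which restricts to $\ell$ along each projection: use the product ultrafilter in (a), and the pull-backs of all the $H_i$ from all factors in (b).

\begin{Lemma}\label{lem:Yuan}
Let $L,M$ be nef classes on a model of dimension $d$.
Put $D=\deg(L^d)$, $D'=D-d\deg(L^{d-1}M)$ and $I=L^{d+1}-(d+1)L^dM$.
If $D'>0$, then for every height functional $\ell$,
\[
(d+1)\,\ell(L-M)\geq\min\{I/D,\ I/D'\}.
\]
\end{Lemma}

\begin{proof}
By continuity we may assume that $L$ and $M$ are $\QQ$-line bundles.
Let $c\geq 0$.
Applying (A2) to $(L+c\one,M)$, we get $\ell(L-M)\geq-c$ if $I+(d+1)cD'>0$.
Applying it to $(L,M+c\one)$, we get $\ell(L-M)\geq c$ if $I-(d+1)cD>0$.
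\end{proof}

Let $H$ and $M$ be nef, with $\deg(H^d)>0$.
Taking for $L$ a large multiple of $H$, we find a constant $c$, independent of $\ell$, with
\begin{equation}\label{eq:compare}
\ell(M)\leq c\,(1+\ell(H)).
\end{equation}
For $\QQ$-line bundles the same argument gives $h_M\leq c(1+h_H)$ on a dense open set.
In particular the limit in (a) is finite.

\section{Real endomorphisms and Betti maps}\label{sec:Betti}

Let $A$ be an abelian variety over $\KK$ with a symmetric ample line bundle, and let $\sigma\in A(\KK)$.
We say that $\sigma$ \emph{generates} $A$ if it lies in no proper algebraic subgroup.
We spread $(A,\sigma)$ out to an abelian scheme $\cA$ with a section over a model $X$ of $\KK$, over which all endomorphisms are defined.

Over a simply connected open set $\Delta\subseteq X(\CC)$ we identify the spaces $H_1(\cA_x,\RR)$ with one real vector space $V$.
The Lie algebra of $\cA_x$ is $V$ with a complex structure $J_x$ and a hermitian norm given by the polarization.
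A logarithm of $\sigma$ is a real analytic map $b:\Delta\to V$, the \emph{Betti map}.
The spaces
\[
F_x=\{v+iJ_xv\mid v\in V\}\subset V\otimes\CC
\]
form a holomorphic subbundle, and $b$ is holomorphic modulo $F$.
Hence $db:T_xX\to(V,J_x)$ is complex linear.
For a fixed $u\in V$, the map $u+iJu$ is a section of $F$, so the differential of $x\mapsto J_xu$ is complex linear as well.
All dimensions and codimensions are complex unless the contrary is indicated.

Put $R=\End(A)\otimes\RR$.
A subspace $\Lambda\subseteq V$ is \emph{admissible} if it is the kernel, or equivalently the image, of an element of $R$.
Since $R$ is semisimple, sums and intersections of admissible subspaces are admissible, and the orthogonal projector $p_\Lambda$ with kernel $\Lambda$ belongs to $R$.
For an abelian subvariety $C$, the subspace $V(C)=H_1(C,\RR)$ is admissible.
The types of $A$ and the integer $\delta$ are defined as in the introduction.
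Thus $b_t$ is the dimension of a minimal non-zero admissible subspace of $V_t$.
We write $V=V^{c}\oplus V^{nc}$, where $V^c$ is the sum of the constant types.
Finally, we put
\[
e_X(\Lambda)=\min_x\codim\bigl(db(T_xX)+\Lambda\bigr).
\]

The line bundle on $A$ has a canonical nef adelic extension $\overline L$ to $\cA$ \cite[Chapter~6]{YZ}.
The quadratic map $\psi\mapsto\sigma^*\psi^*\overline L$ extends to $R$ and gives nef classes $L(\psi)$ on $X$.
The height function of $L(\psi)$ is $\hat h(\psi\sigma(x))$, and its curvature is the hermitian form $|\psi\,db|^2$.
The same notation is used for real homomorphisms into other polarized abelian varieties.
Since $L(\psi)$ depends linearly on $\psi^\dagger\psi$, where $\dagger$ is the Rosati involution, we have
\begin{equation}\label{eq:norm}
L(\rho\psi)\leq|\rho|^2L(\psi)
\end{equation}
for the operator norm $|\rho|$.

All the results of the introduction will follow from the next theorem, which is proved in \S\ref{sec:end}.

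\begin{Theorem}\label{thm:main}
Assume that $\sigma$ generates $A$.
There is an $\epsilon_0>0$ such that $\ell(L(p_\Lambda))\geq\epsilon_0$ for every height functional $\ell$ on $\KK$ and every admissible $\Lambda$ with $e_X(\Lambda)>\delta$.
\end{Theorem}

We end this section with the lemma through which monodromy enters.

\begin{Lemma}\label{lem:monodromy}
Assume that $\sigma$ generates $A$.
Let $\Xi$ be a constant alternating form on $V$ of degree $2\dim X$, with $b^*\Xi=0$ on $\Delta$.
Then $(b+Ju)^*\Xi=0$ on $\Delta$ for every $u\in V^{nc}$.
\end{Lemma}

\begin{proof}
The map $b$ extends to the universal cover $\widetilde X$, and $b(\gamma x)=g_\gamma b(x)$ for affine transformations $g_\gamma$ of $V$.
Let $G$ be the Zariski closure of the $g_\gamma$.
By a theorem of Andr\'e \cite[\S\S5 and 7]{An}, $G$ contains the translations by $V^{nc}$.
Let us recall the reason.
By his normality theorem, the translations in $G^0$ form a sub-Hodge structure $V(C)$.
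The quotient $G^0/V(C)$ is semisimple, so it has a fixed point in $V/V(C)$.
By Manin's theorem of the kernel, $\sigma$ is then torsion in the non-constant part of $A/C$, and that part must be zero.

The hermitian form of the polarization is definite on $F_x$ and on $\overline{F_y}$, with opposite signs.
Thus $F_x\oplus\overline{F_y}=V\otimes\CC$ for all $x,y\in\widetilde X$.
For $g\in G$, let $B_g(x,y)$ be the intersection point of the affine subspaces
\[
g\bigl(b(x)+F_x\bigr)\quad\text{and}\quad b(y)+\overline{F_y},
\]
whenever they are transverse.
It is holomorphic in $(x,\bar y)$, and $B_1(x,x)=b(x)$.
The form $B_1^*\Xi$ is holomorphic of top degree, and its pull-back to the diagonal vanishes over $\Delta$.
The diagonal is totally real of maximal dimension, so $B_1^*\Xi=0$.

Now $B_{g_\gamma}(x,y)=B_1(\gamma x,y)$, so $B_{g_\gamma}^*\Xi=0$.
At a fixed $(x,y)$, the form $B_g^*\Xi$ is a regular function of $g$ on a Zariski open subset of $G$ which contains all $g_\gamma$ and all translations.
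Therefore it vanishes when $g$ is the translation by $\lambda u$, for any $\lambda\in\CC$.
For this $g$,
\[
B_g(x,x)=b(x)+\tfrac{\lambda}{2}(u-iJ_xu),
\]
and we take $\lambda=2i$.
\end{proof}

\section{The rank of the Betti map in a tower}\label{sec:rank}

For an algebraically closed field $F$, we write $F(A,\sigma)$ for the smallest algebraically closed extension of $F$ over which the pair $(A,\sigma)$ is defined.
It is the algebraic closure of the field generated by a moduli point of the pair.

Let $\mathbf u:\mathfrak H_g\times\CC^g\to\mathfrak A_g$ uniformize the universal abelian variety with level structure.
We use two theorems of Gao.
\begin{enumerate}
\item[(G1)] \cite[Theorem~1.1]{GaAS} Let $P$ be a connected, locally closed complex submanifold of $\mathfrak H_g\times\CC^g$, and let $N$ be the smallest bi-algebraic subvariety containing $\mathbf u(P)$. Then
\[
\dim P^{\rm Zar}+\dim\mathbf u(P)^{\rm Zar}\geq\dim P+\dim N .
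\]
\item[(G2)] \cite[Proposition~1.1]{GaAPZ}, \cite[\S5]{GaBetti} Over a finite cover of its image in the moduli space, $N$ is the translate of an abelian subscheme $\mathcal C$ by a torsion section and by a constant section of an isotrivial abelian subscheme.
\end{enumerate}

\begin{Lemma}\label{lem:Ax}
Let $Z$ be a smooth variety over an algebraically closed field $F\subset\CC$, carrying an abelian scheme with a section.
Assume that the section $\sigma$ generates the geometric generic fiber $A$.
Let $z\in Z(\CC)$ be generic over $F$.
Let $\Lambda\subseteq V$ be a real subspace which is $J$-stable near $z$, and assume that $db$ modulo $\Lambda$ has constant rank $r$ near $z$.
Then there is an abelian subvariety $C\subseteq A$ with
\[
r\geq\trdeg_FF(A/C,\sigma)+\dim\,(V(C)+\Lambda)/\Lambda .
\]
\end{Lemma}

\begin{proof}
The fiber $\cF$ of $b$ modulo $\Lambda$ through $z$ has complex tangent spaces.
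Near $z$ it is therefore a connected complex manifold, of dimension $\dim Z-r$.
Let $Z'$ be its Zariski closure over $\CC$.
After an isogeny and a finite cover we have a moduli map $\mu:Z\to\mathfrak A_g$, with a local lift $\tilde\mu$.
Let $P$ be the image under $\tilde\mu$ of a small open subset of $\cF$ where $\tilde\mu|_{\cF}$ has maximal rank.
Take $N$ and $\mathcal C$ as in (G1) and (G2), and let $\widetilde N$ be a component of $\mathbf u^{-1}(N)$ containing $\tilde\mu(\cF)$.
Since $z$ is generic, the fiber of $\mathcal C$ at $z$ is an abelian subvariety $C$ of $A$.
Put $c=\dim\,(V(C)+\Lambda)/\Lambda$.

Let $\pi_\tau:V\otimes\CC\to\CC^g$ be the period map at $\tau\in\mathfrak H_g$.
Consider the algebraic condition on $(\tau,w)\in\widetilde N$
\[
\dim\bigl(\pi_\tau(\Lambda\otimes\CC)+\CC\,(w-\pi_\tau b(z))\bigr)\leq\tfrac12\dim_{\RR}\Lambda .
\]
It says that $\Lambda$ is $J_\tau$-stable and $w\in\pi_\tau(b(z)+\Lambda)$, so it holds on $P$.
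The fibers of $\widetilde N$ over $\mathfrak H_g$ are cosets of $V(C)$, and in each of them the condition defines a subset of codimension at least $c$.
Hence $\dim P^{\rm Zar}\leq\dim N-c$, and (G1) gives $\dim\mu(Z')-\dim P\geq c$.
The general fibers of $\mu$ on $Z'$ have dimension at least that of its general fibers on $\cF$.
Therefore
\[
\dim Z'-\dim\cF\geq c .
\]

The point $\sigma(z)$ generates $A/C$.
So the isotrivial subscheme in (G2) surjects onto the quotient by $\mathcal C$, and the moduli point of $(A/C,\sigma)$ is constant on $\cF$, hence on $Z'$.
Since $z$ is generic over $F$, this gives $\dim Z-\dim Z'\geq\trdeg_FF(A/C,\sigma)$.
We add the two inequalities.
\end{proof}

Now consider algebraically closed fields
\[
k=K_{-1}\subseteq K_0\subseteq\dots\subseteq K_s=\KK,
\]
with models $X_i$ joined by smooth morphisms, and put $X=X_s$.
Suppose that $A=\prod_{i=0}^sA_i$, that $\sigma=(\sigma_i)$ generates $A$, and that $(A_i,\sigma_i)$ is defined over $K_i$.
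Let $b_i$ be the Betti map of $\sigma_i$, with values in $V_i=V(A_i)$.
For $x\in X(\CC)$, let $T_{i,x}\subseteq V_i$ be the image under $db_i$ of the relative tangent space $T(X_i/X_{i-1})$, and put $T_x=\bigoplus_iT_{i,x}$.
For a subspace $\Lambda\subseteq V$ which is $J_x$-stable for all $x$, we put
\[
e(\Lambda)=\min_x\codim(T_x+\Lambda).
\]
The minimum is attained outside a proper real analytic subset.
From now on, $C$ denotes a product $\prod C_i$ of abelian subvarieties $C_i\subseteq A_i$, and
\[
d_i(C)=\trdeg_{K_{i-1}}K_{i-1}(A_i/C_i,\sigma_i),\qquad d(C)=\sum_id_i(C).
\]

\begin{Proposition}\label{prop:rank}
$e(\Lambda)=\max_C\bigl\{\codim(\Lambda+V(C))-d(C)\bigr\}$.
\end{Proposition}

\begin{proof}
The image of $T_{i,x}$ in $V_i/V(C_i)$ has dimension at most $d_i(C)$.
This gives the inequality $\geq$.

Write $T_{\leq i}=\sum_{j\leq i}T_{j,x}$.
There are countably many $C$.
So we can choose $x$ generic over $k$, such that $\dim(T_{\leq i}+\Lambda+V(C))$ is maximal at $x$ for all $i$ and $C$.
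Starting with $\Lambda_s=\Lambda$, we construct $C_i$ and $\Lambda_{i-1}=\Lambda_i+V(C_i)$ by descending induction.
Along the fiber of $X_i\to X_{i-1}$ through the image of $x$, the space $T_{\leq i-1}+\Lambda_i$ is constant and $J$-stable.
We apply Lemma~\ref{lem:Ax} to the component of this fiber through that point, with $F=K_{i-1}$ and the subspace $V_i\cap(T_{\leq i-1}+\Lambda_i)$.
It gives $C_i$ with
\[
\dim(T_{\leq i}+\Lambda_i)\geq d_i(C)+\dim(T_{\leq i-1}+\Lambda_{i-1}).
\]
Adding these inequalities, we get $\dim(T_x+\Lambda)\geq d(C)+\dim(\Lambda+V(C))$.
\end{proof}

We say that a pair $(\Lambda,C)$ is \emph{tight} if $V(C)\subseteq\Lambda$ and $e(\Lambda)=\codim\Lambda-d(C)$.
Since $e$ decreases when $\Lambda$ grows, the proposition has the following consequence.

\begin{Corollary}\label{cor:tight}
For each $\Lambda$ there is a $C$ such that $(\Lambda+V(C),C)$ is tight and $e(\Lambda+V(C))=e(\Lambda)$.
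\end{Corollary}

\section{Equidistribution with several scales}\label{sec:equi}

In this section no section is assumed to generate.
We are given smooth morphisms of smooth quasi-projective varieties
\[
X=X_s\to Y_s\to X_{s-1}\to\dots\to X_0\to Y_0\to X_{-1}=\operatorname{Spec}k,
\]
and polarized abelian schemes $\cA'_i$ over $Y_i$, with sections $\sigma'_i$ and Betti maps $b_i$ with values in $V'_i$.
We put $d=\dim X$, and denote the map $X\to Y_0$ by $\pi$.
We are also given height functionals $\ell_n$ on $X$, and positive numbers $a_0=1,a_1,\dots,a_s$ depending on $n$.
We assume that $a_{i+1}/a_i\to0$, and that $a_i\ell_n(M)$ is bounded for each class $M$ on $X_i$.

Let $\lambda_n$ be the real endomorphism of $\cA'=\prod\cA'_i$ which is $\sqrt{a_i}$ on $\cA'_i$.
Let $\psi$ be a real homomorphism from $\cA'$ to a polarized abelian scheme over $X$.
We call $\psi$ \emph{null} if $\ell_n(L(\psi\lambda_n))\to0$.
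We call it \emph{immersive} if the map
\begin{equation}\label{eq:graded}
\bigoplus_iT(Y_i/X_{i-1})\ni(v_i)\longmapsto\psi\Bigl(\sum_idb_i(v_i)\Bigr)
\end{equation}
is injective at some point of $X(\CC)$, and hence on a dense open set.

Choose $a'_i>0$ with $a'_i/a_i\to0$ and, for $i<s$, $a_{i+1}/a'_i\to0$.
We give weight $a_i$ to $Y_i$ and weight $a'_i$ to $X_i$, so that each weight is negligible compared with the one below it in the tower.
Put
\[
w_n=\prod_ia_i^{\dim Y_i-\dim X_{i-1}}\,(a'_i)^{\dim X_i-\dim Y_i}.
\]
Fix nef classes $H_i$ on $X_i$ with smooth metrics of positive curvature, and set
\[
N_n=L(\psi\lambda_n)+\sum_ia'_iH_i,\qquad M_n=\sum_ia_iG_i+\sum_ia'_iH_i,
\]
where the $G_i$ are nef classes on $Y_i$.
By \eqref{eq:norm} we can choose the $G_i$, independent of $n$, so that $N_n\leq M_n$.
If $\psi$ is null, then $\ell_n(N_n)\to0$.

On the graded tangent space $\bigoplus T(Y_i/X_{i-1})\oplus\bigoplus T(X_i/Y_i)$ we consider the hermitian form
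\begin{equation}\label{eq:form}
q_\psi(v,v')=\Bigl|\psi\Bigl(\sum_idb_i(v_i)\Bigr)\Bigr|^2+\sum_i|v'_i|^2_{c_1(H_i)} .
\end{equation}
The $d$-th power of the associated $(1,1)$-form is a non-negative form $\mu_\psi$ of top degree on $X(\CC)$.
It is positive exactly where \eqref{eq:graded} is injective.

\begin{Lemma}\label{lem:estimates}
\begin{enumerate}
\item $c_1(N_n)^d/w_n\to\mu_\psi$ in $L^1(X(\CC))$.
\item $\deg(M_n^d)=O(w_n)$ and $M_n^{d+1}=O(w_n)$. If $G_0=0$, then $M_n^{d+1}=o(w_n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We treat the weights as variables and expand $c_1(N_n)^d$ in monomials, whose exponents are half-integers with sum $d$.
The coefficients are linear combinations of products of curvature forms of fixed nef classes, so they are integrable by (A3).
A coefficient vanishes unless, for each variety in the tower, the exponents of its weight and of the weights below it add up to at most its dimension.
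Every such monomial other than $w_n$ is $o(w_n)$.

To identify the coefficient of $w_n$, split the tangent space at a point into its graded pieces, and rescale each piece by the inverse square root of its weight.
The form $c_1(N_n)$ then converges to $q_\psi$.
This proves (1).

The same count and (A1) give $\deg(M_n^d)=O(w_n)$.
In a non-zero term of $M_n^{d+1}$, remove one factor coming from the lowest variety that occurs.
By (A1) the remaining exponents satisfy the above condition.
So the term is at most a constant times $w_n$ times the largest weight present, which is $1$ in general and at most $a'_0$ if $G_0=0$.
\end{proof}

\begin{Proposition}\label{prop:equi}
Let $\psi$ be null and immersive.
\begin{enumerate}
\item If $\dim Y_0>0$, then for every real $\phi\in C^\infty_c(Y_0(\CC))$,
\[
\lim_n\ell_n(\OO(\phi))=\int\phi\,\pi_*\mu_\psi\Big/\int\mu_\psi .
\]
Thus $\pi_*\mu_\psi$ is independent of $\psi$ up to a positive factor.
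\item If $\cA'_0=0$, then $a_i\ell_n(G)\to0$ for every $i\geq1$ and every nef class $G$ on $Y_i$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By (A3) and Lemma~\ref{lem:estimates}, $D_n=\deg(N_n^d)$ satisfies $D_n/w_n\to\int\mu_\psi>0$.

(1) Choose a class $H$ on $Y_0$ such that $H\pm\OO(\phi)$ are nef, for instance a large multiple of an arithmetically ample hermitian line bundle on a smooth compactification.
Enlarge $G_0$ so that $2H\leq G_0$.
For small $\eta>0$, we apply Lemma~\ref{lem:Yuan} to
\[
L=N_n+\eta(H+\OO(\phi)),\qquad M=\eta H .
\]
Each of the nef classes $N_n$, $H$ and $H+\OO(\phi)$ is $\leq M_n$.
So Lemma~\ref{lem:estimates} shows that $D$ and $D'$ are both $D_n(1+O(\eta))$.
Together with $N_n^{d+1}\geq0$, it also shows that
\[
I\geq(d+1)\,\eta\int\phi\,c_1(N_n)^d-O(\eta^2w_n).
\]
The constants are independent of $n$ and $\eta$.
Therefore
\[
\ell_n(N_n)+\eta\,\ell_n(\OO(\phi))\geq\frac{\eta}{D_n}\int\phi\,c_1(N_n)^d-O(\eta^2).
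\]
Let $n\to\infty$, divide by $\eta$, and let $\eta\to0$.
Then replace $\phi$ by $-\phi$.

(2) We may take $G_0=0$ and $G_i\geq G$.
Apply Lemma~\ref{lem:Yuan} to $L=N_n$ and $M=\eta M_n$, where $\eta>0$ is fixed and so small that $D'\geq D_n/2$ for large $n$.
Since $I\geq-(d+1)\eta M_n^{d+1}=-o(w_n)$, we get $\eta\,\ell_n(M_n)\leq\ell_n(N_n)+o(1)$, which tends to $0$.
\end{proof}

Next we show that the limit measure has constant coefficients in Betti coordinates.
Let $\Delta\subseteq Y_0(\CC)$ be a simply connected open set, and let $\beta:\Delta\to V'_0$ be a smooth map with complex linear differential.
We denote by $\mu_\psi[\beta]$ the form on $\pi^{-1}(\Delta)$ obtained by replacing $b_0$ with $\beta$ in \eqref{eq:form}.

\begin{Lemma}\label{lem:flat}
There is a constant alternating form $\Omega_\psi$ of degree $2\dim Y_0$ on $V'_0/(V'_0\cap\ker\psi)$ such that $\pi_*\mu_\psi[\beta]=\beta^*\Omega_\psi$ for every such $\beta$.
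\end{Lemma}

\begin{proof}
Up to isogeny, write $\cA'=\cA^\flat\times\cA^\sharp$, where $\cA^\flat$ collects the isotypic components of the simple factors that occur in $\cA'_0$.
Then $\cA^\flat$ and its endomorphisms come from $Y_0$.
The class $L(\psi\lambda_n)$ is the sum of a class coming from $\cA^\sharp$ and a class coming from $\cA^\flat$.
Over $\Delta$, the scheme $\cA^\flat$ is diffeomorphic to the product of $\Delta$ and a real torus, and the curvature of the second class is pulled back from a translation invariant form on this torus.
Taking the coefficient of $w_n$ as in Lemma~\ref{lem:estimates}, we obtain a finite sum
\[
\mu_\psi[\beta]=\sum_\alpha\pi^*\beta^*\Omega_\alpha\wedge\theta_\alpha\wedge\Theta_\alpha .
\]
Here $\Omega_\alpha$ is a constant form of degree $2\dim Y_0$ on $V'_0/(V'_0\cap\ker\psi)$, the form $\theta_\alpha$ is pulled back from an invariant form on the torus, and $\Theta_\alpha$ is a product of curvature forms of nef classes.
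None of them depends on $\beta$.

Choose a smooth variety $\overline X\supseteq X$, projective over $Y_0$, such that the section extends to a morphism $\overline X\to\cA^\flat$.
Then $\theta_\alpha$ is smooth and closed on the part of $\overline X$ above $\Delta$.
The closed positive form $\Theta_\alpha$ has locally finite mass on $\overline X$ by (A3).
By the Skoda--El Mir theorem \cite[Chapter~III, \S2]{De}, its extension by zero is a closed current.
Hence $\pi_*(\theta_\alpha\wedge\Theta_\alpha)$ is a closed current of degree $0$ on $\Delta$, that is, a constant $c_\alpha$.
We take $\Omega_\psi=\sum c_\alpha\Omega_\alpha$.
\end{proof}

\section{The corank of a null subspace}\label{sec:null}

We return to the tower $K_i$ and the generating point $\sigma=(\sigma_i)$ of \S\ref{sec:rank}, with a product polarization on $A$.
Let $\ell_n$ be height functionals on $\KK$, and let $a_0=1,a_1,\dots,a_s$ be positive sequences with $a_{i+1}/a_i\to0$.
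For $f\in\KK$, we put $h_n(f)=1+\ell_n(f^*\overline{\OO}(1))$, with the Fubini--Study metric on $\mathbb P^1$.
We assume the following.
\begin{enumerate}
\item[(S1)] For $f\in K_i$, the sequence $a_ih_n(f)$ is bounded. If $i\geq1$ and $f\notin K_{i-1}$, it is also bounded away from $0$.
\item[(S2)] For $i\geq1$, no non-zero quotient of $(A_i,\sigma_i)$ is defined over $K_{i-1}$.
\end{enumerate}
By \eqref{eq:compare}, $a_i\ell_n(M)$ is bounded for each class $M$ on a model of $K_i$.

Let $\lambda_n\in R$ be $\sqrt{a_i}$ on $A_i$.
An admissible subspace $\Lambda$ is \emph{null} if $\ell_n(L(p_\Lambda\lambda_n))\to0$.
An admissible subspace containing a null one is null.

For any $C$ we can apply \S\ref{sec:equi}, taking for $\cA'_i$ the quotient $A_i/C_i$ and for $Y_i$ a model of $K_{i-1}(A_i/C_i,\sigma_i)$.
If $V(C)\subseteq\Lambda$, then $p_\Lambda$ factors through $\cA'$.
The source of \eqref{eq:graded} then has dimension $d(C)$, and its image is $p_\Lambda(T_x)$.
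Thus $p_\Lambda$ is immersive if and only if $(\Lambda,C)$ is tight.

\begin{Proposition}\label{prop:constant}
If $\Lambda$ is null and contains $V_0\cap V^{nc}$, then $e(\Lambda)=0$.
\end{Proposition}

\begin{proof}
Let $\Lambda$ be a maximal counterexample, and put $p=p_\Lambda$.
By Corollary~\ref{cor:tight} and maximality, $(\Lambda,C)$ is tight for some $C$.
Let $X^\circ\subseteq X(\CC)$ be the dense open set where \eqref{eq:graded} is injective for $p$.
We may assume that the local system $V^c$ is trivial.

\begin{Claim}
A vector $u\in V^c$ which lies in $T_x+\Lambda$ for all $x\in X^\circ$ lies in $\Lambda$.
\end{Claim}

Suppose that $u\notin\Lambda$.
Since $J$ is constant on $V^c$, the space $\Lambda+\CC u$ is $J$-stable everywhere, and $e(\Lambda+\CC u)=e(\Lambda)$.
By Proposition~\ref{prop:rank} there is a $C'$ with
\[
\codim(\Lambda+\CC u+V(C'))-d(C')=e(\Lambda)>0 .
\]
The same proposition gives $e(\Lambda+V(C'))>0$, so $V(C')\subseteq\Lambda$ by maximality.
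But then $e(\Lambda)\geq\codim\Lambda-d(C')=e(\Lambda)+1$.
This proves the claim.

\medskip
Choose $x_1,\dots,x_m\in X^\circ$, with $m\geq 2$, such that $V^c\cap\bigcap_j(T_{x_j}+\Lambda)\subseteq\Lambda$.
We apply \S\ref{sec:equi} to the $m$-th power over $k$ of the tower attached to $C$.
We use the product functionals, and the sums of the pull-backs of the $H_i$.
Write $p=p^c+p^{nc}$ according to $V=V^c\oplus V^{nc}$, and consider
\[
\psi_1(z_1,\dots,z_m)=(pz_j)_j,\qquad
\psi_2(z_1,\dots,z_m)=\bigl(p^{nc}z_j,\ p^cz_j-p^cz_1\bigr)_j .
\]
The differences make sense because the constant part of $A$ is the same in all factors.
Both homomorphisms are null by \eqref{eq:norm}, and $\psi_1$ is immersive.
So is $\psi_2$.
Indeed, if $z_j\in T_{x_j}$ and $\psi_2(z_1,\dots,z_m)=0$, then all $pz_j$ are equal to one vector $u\in V^c$.
It lies in every $T_{x_j}+\Lambda$, so $u=pu=0$.

Suppose first that $\dim Y_0>0$.
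By Proposition~\ref{prop:equi}(1), the measures $\pi_*\mu_{\psi_1}$ and $\pi_*\mu_{\psi_2}$ on $Y_0^m(\CC)$ are proportional.
By Lemma~\ref{lem:flat} they have continuous densities.
The first is a multiple of the $m$-fold product of $\pi_*\mu_p$, so its density is positive at some diagonal point $(y,\dots,y)$.
The second is pulled back by the composite of $\psi_2$ with the Betti map of $Y_0^m$.
As $p^{nc}$ kills $V_0$, this map is constant along the diagonal.
So the second density vanishes there, which is a contradiction.

Suppose now that $\dim Y_0=0$, so that $(A_0/C_0,\sigma_0)$ is defined over $k$.
Its $m$ copies cancel in $\psi_2$, and we may replace the bottom abelian scheme by $0$ without changing $L(\psi_2\lambda_n)$.
By Proposition~\ref{prop:equi}(2), $a_ih_n(f)\to0$ for all $i\geq1$ and all rational functions $f$ on $Y_i$.
By (S1) and (S2), this forces $C_i=A_i$ for $i\geq1$.
Thus $p$ factors through $A_0/C_0$, and $\ell_n(L(p\lambda_n))$ is the N\'eron--Tate height over $k$ of $p\sigma_0$.
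This number is independent of $n$, so it is zero.
The N\'eron--Tate form over $k$ is positive definite after tensoring with $\RR$, and $\sigma_0$ generates $A_0/C_0$.
Hence $p=0$, which contradicts $e(\Lambda)>0$.
\end{proof}

\begin{Proposition}\label{prop:moving}
Let $\Lambda$ be null and $(\Lambda,C)$ tight.
Let $t$ be a moving type, and let $U\subseteq V_0\cap V_t$ be a minimal non-zero admissible subspace with $U\not\subseteq\Lambda$.
Then
\[
e(\Lambda+U)\geq e(\Lambda)-b_t+1 .
\]
\end{Proposition}

\begin{proof}
By minimality $U\cap\Lambda=0$, so $\codim(\Lambda+U)-d(C)=e(\Lambda)-b_t$.
By Proposition~\ref{prop:rank} it suffices to show that $(\Lambda+U,C)$ is not tight.
Suppose that it is.
Then
\[
\psi_1=p_{\Lambda+U}\quad\text{and}\quad\psi_2=(p_{\Lambda+U},\,p_\Lambda)
\]
are both null and immersive.
We regard $U$ as a subspace of $V'_0=V_0/V(C_0)$.
The images of $U$ under $R$ span $V_t$, so $J$ is not locally constant on $U$.
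In particular $\dim Y_0>0$, and there is a $u\in U$ such that $d(Ju)\neq0$ on a dense open subset of a simply connected open set $\Delta\subseteq Y_0(\CC)$.

By Proposition~\ref{prop:equi}(1) and Lemma~\ref{lem:flat}, there is a $c>0$ with
\[
b_0^*(\Omega_{\psi_2}-c\,\Omega_{\psi_1})=0 .
\]
For real $r$, put $\beta_r=b_0+rJu$.
By Lemma~\ref{lem:monodromy}, applied to $A_0/C_0$ over $Y_0$, the same identity holds for $\beta_r$.
Since $Ju$ takes its values in $U\subseteq\ker\psi_1$, we get
\begin{equation}\label{eq:const}
\pi_*\mu_{\psi_2}[\beta_r]=c\,\beta_r^*\Omega_{\psi_1}=c\,b_0^*\Omega_{\psi_1},
\end{equation}
which does not depend on $r$.

On the other hand, $\mu_{\psi_2}[\beta_r]\geq0$ is the top power of the hermitian form
\[
q_{\psi_1}(v,v')+\Bigl|p_\Lambda\Bigl(r\,d(Ju)(v_0)+\sum_idb_i(v_i)\Bigr)\Bigr|^2 .
\]
On a dense open subset of $\pi^{-1}(\Delta)$, the form $q_{\psi_1}$ is positive definite and $d(Ju)\neq0$.
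As $p_\Lambda$ is injective on $U$, the determinant tends to infinity there when $r\to\infty$.
By Fatou's lemma this contradicts \eqref{eq:const}.
\end{proof}

\begin{Theorem}\label{thm:null}
If $\Lambda$ is null, then $e(\Lambda)\leq\delta$.
\end{Theorem}

\begin{proof}
Adding the unitary pieces $V_t$ to $\Lambda$ lowers $e(\Lambda)$ by at most the sum of their dimensions.
So we assume that $\Lambda$ contains them.
Let $\mathcal T(\Lambda)$ be the set of moving types $t$ with $V_0\cap V_t\not\subseteq\Lambda$.
We prove
\[
e(\Lambda)\leq\sum_{t\in\mathcal T(\Lambda)}(b_t-1)
\]
by induction on the cardinality of $\mathcal T(\Lambda)$.
By Corollary~\ref{cor:tight} we may assume that $(\Lambda,C)$ is tight for some $C$.
If $\mathcal T(\Lambda)$ is empty, Proposition~\ref{prop:constant} applies.

Otherwise take $t\in\mathcal T(\Lambda)$ and a minimal non-zero admissible subspace $U_0\subseteq V_0\cap V_t$.
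The spaces $\rho U_0$, for $\rho\in\End(A_0)\otimes\RR$, span $V_0\cap V_t$.
So for each $C'$ with $t\in\mathcal T(\Lambda+V(C'))$, the condition $\rho U_0\subseteq\Lambda+V(C')$ defines a proper linear subspace of elements $\rho$.
Choose $\rho$ outside these countably many subspaces, and put $U=\rho U_0$.

Let $C'$ attain the maximum in Proposition~\ref{prop:rank} for $\Lambda+U$.
If $t\in\mathcal T(\Lambda+V(C'))$, then $U\cap(\Lambda+V(C'))=0$, and Propositions~\ref{prop:rank} and~\ref{prop:moving} give
\[
e(\Lambda)\geq\codim(\Lambda+V(C'))-d(C')=e(\Lambda+U)+b_t\geq e(\Lambda)+1 .
\]
This is absurd.
Hence $\Lambda'=\Lambda+U+V(C')$ satisfies $\mathcal T(\Lambda')\subseteq\mathcal T(\Lambda)\setminus\{t\}$.
Since $e(\Lambda')=e(\Lambda+U)\geq e(\Lambda)-(b_t-1)$, the induction hypothesis for $\Lambda'$ finishes the proof.
\end{proof}

\section{The uniform relative Bogomolov theorem}\label{sec:end}

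\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there are $\ell_n$ and $\Lambda_n$ with $e_X(\Lambda_n)>\delta$ and $\ell_n(L(p_{\Lambda_n}))\to0$.
By \eqref{eq:norm}, this is preserved by isogenies and by changes of polarization.

We first separate the scales.
Since $\KK$ is countable, we may assume that $h_n(f)/h_n(g)$ converges in $[0,\infty]$ for all $f,g\in\KK$.
By \eqref{eq:compare}, the set $\{f\mid h_n(f)=O(h_n(g))\}$ is an algebraically closed field for each $g$.
These fields form a finite chain $K_0\subsetneq\dots\subsetneq K_s=\KK$, where $K_0$ consists of the $f$ with $h_n(f)$ bounded.
Put $a_0=1$, and for $i\geq1$ put $a_i=1/h_n(f_i)$ with $f_i\in K_i\setminus K_{i-1}$.
Then $a_{i+1}/a_i\to0$, and (S1) holds.

If two quotients of $(A,\sigma)$ are defined over $K_i$, then so is the image of $(A,\sigma)$ in their product.
Hence there is a largest such quotient.
By Poincar\'e's theorem we may assume that $A=\prod A_j$, with a product polarization, and that this largest quotient is $\prod_{j\leq i}A_j$.
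Then (S2) holds.

Next we pass to a limit.
Let $p_n$ be the orthogonal projector with kernel $\lambda_n\Lambda_n$.
Along a subsequence, $p_n$ converges in $R$ to a projector $p_\Lambda$ of the same rank.
The element $p_n\lambda_n$ kills $\Lambda_n$ and has norm at most $1$, so $L(p_n\lambda_n)\leq L(p_{\Lambda_n})$.
Therefore
\[
L(p_\Lambda\lambda_n)\leq2L(p_{\Lambda_n})+2|p_\Lambda-p_n|^2L(\lambda_n).
\]
Since $\ell_n(L(\lambda_n))$ is bounded, $\Lambda$ is null.

Finally, fix $x\in X(\CC)$ and split $T_xX$ into the pieces $T(X_i/X_{i-1})$, compatibly with the tower.
Let $\kappa_n$ multiply the $i$-th piece by $a_i^{-1/2}$.
Then $\lambda_n\circ db\circ\kappa_n$ converges to a map with image $T_x$.
The rank of $p_n\circ\lambda_n\circ db\circ\kappa_n$ is at most $\codim\Lambda_n-e_X(\Lambda_n)$.
Rank does not increase in the limit, so $\codim(T_x+\Lambda)>\delta$.
As $x$ is arbitrary, this contradicts Theorem~\ref{thm:null}.
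\end{proof}

\begin{Theorem}\label{thm:points}
Let $X\subseteq\cA$ be generating, let $\KK$ be the algebraic closure of $k(X)$, and let $\sigma$ be the generic point of $X$.
Then Theorems~\ref{thm:A} and~\ref{thm:B} hold for every positive $\epsilon$ smaller than the constant $\epsilon_0$ of Theorem~\ref{thm:main}.
\end{Theorem}

\begin{proof}
Note that $\hat h_{\cB}$ is the height function of $L(p_{V(\cB)})$, and that $e_X(\cB)=e_X(V(\cB))$.

Suppose that the set in Theorem~\ref{thm:B} is dense.
Choose an ultrafilter $\cU$ containing it and all dense open sets, and let $\ell$ be its height functional.
For each point $x$ of the set, choose a subscheme $\cB(x)$ as in the statement.
Along $\cU$, the projectors $p_{V(\cB(x))}$ converge to a projector $p_\Lambda$, and $e_X(\Lambda)>\delta$ by semicontinuity of the rank.
Since $\hat h(x)$ is bounded along $\cU$, we get $\ell(L(p_\Lambda))\leq\epsilon$.
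This contradicts Theorem~\ref{thm:main}.

Suppose now that the set in Theorem~\ref{thm:A} is dense for some $\cB$.
We apply Corollary~\ref{cor:tight} with $s=0$, in which case $e=e_X$.
It gives a $C$ such that $\cB'=\cB+C$ satisfies $e_X(\cB')>\delta$ and $(V(\cB'),C)$ is tight.
The class $L(p_{V(\cB')})$ comes from a nef $\QQ$-line bundle on a model $Y$ of $k(A/C,\sigma)$, and by tightness and (A3) it has positive degree there.
Since $\hat h_{\cB'}\leq\hat h_{\cB}$, the points of $Y$ where its height is at most $\epsilon$ are dense.
By the remark after \eqref{eq:compare}, a dense set $\Sigma$ of them has bounded Weil height.

Choose a generically finite dominant map $X\dashrightarrow Y\times\mathbb A^r$ over $Y$.
In a suitable dense open subset of $X$, consider the points whose image lies in $\Sigma\times\mathbb A^r$ and has roots of unity as its last $r$ coordinates.
They are dense, have bounded height, and satisfy $\hat h_{\cB'}\leq\epsilon$.
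This contradicts Theorem~\ref{thm:B}.
\end{proof}

\begin{Corollary}\label{cor:Moriwaki}
Corollary~\ref{cor:D} holds.
In particular, for each polarization of positive geometric degree, the vectors of height zero in $B(\overline K)\otimes\RR$ form a space of dimension at most $\lceil d/b\rceil$.
\end{Corollary}

\begin{proof}
Take $\KK=\overline K$, $A=B^r$ and $\sigma=(P_1,\dots,P_r)$.
Then $R=M_r(\RR)$ and $\delta\leq b-1$.
Let $\ell$ be the functional of kind (b) attached to the polarization.
For a point $P$, the number $D\,\ell(P^*\overline L)$ is the N\'eron--Tate height of \cite[\S3.4]{Mo}, since both are given by Tate's limit.

Let $p$ be the orthogonal projector of $\RR^r$ onto the span of $j$ orthonormal eigenvectors of the Gram matrix.
Then $D\,\ell(L(p))$ is the sum of their eigenvalues.
If $j>\lceil d/b\rceil$, then $e_X(\ker p)\geq jb-d>\delta$, so this sum is at least $\epsilon_0D$.
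We may thus take $\epsilon=\epsilon_0/r$.
The last assertion follows by applying the first over finite extensions of $K$.
\end{proof}

\begin{Remark}\label{rem:limits}
The term $b_t-1$ is lost only in Proposition~\ref{prop:moving}, where two measures are needed.
For a section of a non-isotrivial family with endomorphism ring $\ZZ$ over a curve, only one measure is available.
So this case of Zhang's conjecture \cite{ZhICM} is not settled here.

The height bound in Theorem~\ref{thm:B} enters through Lemma~\ref{lem:Yuan}.
A height functional avoids the zero locus of every section, whereas a point whose height determines the weights $a_i$ need not avoid that of a section depending on these weights.
In the constant case this is overcome in \cite{OA1} by the Vojta--R\'emond inequality and Faltings' product theorem.
We do not know a substitute when the abelian variety moves.
\end{Remark}

\begin{thebibliography}{99}

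\bibitem{An}
Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, Compositio Math. 82 (1992), 1--24.

\bibitem{ACZ}
Y. Andr\'e, P. Corvaja and U. Zannier, The Betti map associated to a section of an abelian scheme, Invent. Math. 222 (2020), 161--202.

\bibitem{BC}
F. Barroero and L. Capuano, Linear relations in families of powers of elliptic curves, Algebra Number Theory 10 (2016), 195--214.

\bibitem{De}
J.-P. Demailly, Complex analytic and differential geometry, online book, 2012.

\bibitem{DM}
L. DeMarco and N. M. Mavraki, Elliptic surfaces and intersections of adelic $\RR$-divisors, J. Eur. Math. Soc. 26 (2024).

\bibitem{DGH}
V. Dimitrov, Z. Gao and P. Habegger, A consequence of the relative Bogomolov conjecture, J. Number Theory 230 (2022), 146--160.

\bibitem{GaAPZ}
Z. Gao, A special point problem of Andr\'e--Pink--Zannier in the universal family of abelian varieties, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017), 231--266.

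\bibitem{GaAS}
Z. Gao, Mixed Ax--Schanuel for the universal abelian varieties and some applications, Compositio Math. 156 (2020), 2263--2297.

\bibitem{GaBetti}
Z. Gao, Generic rank of Betti map and unlikely intersections, Compositio Math. 156 (2020), 2469--2509.

\bibitem{GH}
Z. Gao and P. Habegger, The relative Manin--Mumford conjecture, preprint, 2023.

\bibitem{Ge}
T. Ge, Intersecting subvarieties of abelian schemes with group subschemes I, preprint, 2024.

\bibitem{Ku}
L. K\"uhne, The relative Bogomolov conjecture for fibered products of elliptic curves, J. Reine Angew. Math. 795 (2023), 243--270.

\bibitem{Mo}
A. Moriwaki, Arithmetic height functions over finitely generated fields, Invent. Math. 140 (2000), 101--142.

\bibitem{OA1}
OpenAI, The abelian Zilber--Pink conjecture, preprint, 24 September 2026, github.com/openai/math.

\bibitem{OA2}
OpenAI, Effective Zilber--Pink for mixed Shimura varieties, preprint, 11 December 2026, as cited in arXiv:2612.22379.

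\bibitem{Ul}
E. Ullmo, Positivit\'e et discr\'etion des points alg\'ebriques des courbes, Ann. of Math. 147 (1998), 167--179.

\bibitem{Yu}
X. Yuan, Big line bundles over arithmetic varieties, Invent. Math. 173 (2008), 603--649.

\bibitem{YZ}
X. Yuan and S. Zhang, Adelic line bundles on quasi-projective varieties, arXiv:2105.13587.

\bibitem{Zh}
S. Zhang, Equidistribution of small points on abelian varieties, Ann. of Math. 147 (1998), 159--165.

\bibitem{ZhICM}
S. Zhang, Small points and Arakelov theory, Proc. ICM Berlin 1998, Vol. II, 217--225.

\end{thebibliography}
\end{document}
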